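# The Dynamic Scaling Function of the First-order Potts Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamic finite-size scaling is proved for the two-dimensional Potts model with any $q>4$. For the heat-bath dynamics of the bonds, the scaling function is obtained in closed form, in both time and temperature. For the Wolff and Swendsen–Wang algorithms, the scaling form in time is proved, and the time scale is found up to a power of the lattice size.

## 1. Introduction

After a quench to the neighbourhood of a continuous transition, a finite system depends on time only through $t/\tau(L)$ and on temperature only through one scaled variable [1]. Özoğuz, Gündüç and Aydın [2] proposed a law of the same kind for first-order transitions. They ran the Wolff algorithm for $q=6,7$ at the transition point and observed the collapse

$$f_L(t)\approx f\big(t/\tau(L)\big).\tag{1}$$

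Here $\tau(L)$ grows exponentially, at a rate set by the order–disorder surface tension.

Pelissetto and Vicari [3] extended (1) to temperatures within $O(L^{-2})$ of the transition. They assume that the jumps between phases form a Markov chain, and confirm this numerically. Equilibrium fixes the ratio of the two jump rates, but the temperature dependence of their sum is left to be measured. For the Ising model, tunnelling has been described heuristically as a one-dimensional diffusion through states with two interfaces [4]. The rigorous literature gives exponential bounds on $\tau$ with unspecified constants, for large $q$ [5] and for all $q>4$ [6]. It also treats relaxation inside a phase [7].

In this work we prove (1) for every $q>4$ and determine both jump rates exactly. The main step is a gambler's-ruin law: the probability that an ordered strip takes over the torus is asymptotically its area fraction. The argument does not need the value of the interface mobility, which is unknown.

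## 2. Model and Method

Consider $-\beta H=K\sum_{\langle ij\rangle}\delta_{s_i,s_j}$ on the $L\times L$ torus. In the random-cluster representation, a set $\omega$ of open edges with $k(\omega)$ clusters has weight $v^{|\omega|}q^{k(\omega)}$, where $v=e^K-1$. This makes sense for real $q>4$. For integer $q$, the spins are recovered by colouring the clusters uniformly and independently.

At $v=\sqrt q$ the free and wired measures $\phi^0,\phi^1$ on $\mathbb Z^2$ differ. Let $\rho_0<\rho_1$ be their numbers of open edges per site, and let $m_*=\phi^1(0\leftrightarrow\infty)$. Put

$$v=\sqrt q\,\exp\frac{x}{(\rho_1-\rho_0)L^2},\qquad u(\omega)=\frac{|\omega|/L^2-\rho_0}{\rho_1-\rho_0}.$$

To leading order, $x$ is the latent heat times $(K-K_c)L^2$. The equilibrium measure satisfies $\pi_x\propto e^{xu}\pi_0$, and we write $\pi=\pi_0$.

The heat-bath (Sweeny) dynamics $X_t$ resamples each edge at rate one. With $p=v/(1+v)$ and $p'=v/(v+q)$, we realize it by four Poisson clocks per edge. Two of them open and close the edge unconditionally, at rates $p'$ and $1-p$. The other two have rate $p-p'$: one opens the edge if its ends are otherwise connected, and one closes it if they are not. All chains below use the same clocks, so they preserve order. Each $X_t$ is increasing in the opening clocks and decreasing in the closing ones.

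Let $\mathcal E_x$ be the Dirichlet form, $\lambda_x$ the spectral gap, and $\tau(L)=1/\lambda_0$. By monotonicity the gap has an increasing eigenfunction. Average it over the lattice symmetries and rescale it affinely to a function $\psi_x$ equal to $0$ at the empty configuration and $1$ at the full one. Write $\psi=\psi_0$.

We study the operators of [2]:

1. The moments $M^{(k)}=\langle((q\rho-1)/(q-1))^k\rangle$, where $\rho$ is the fraction of the most frequent spin.
2. The Binder cumulant $B=1-M^{(4)}/3(M^{(2)})^2$.
3. The mean fraction $C_m$ of sites in the largest cluster.

The empty configuration corresponds to uniformly random spins.

Let $\mathcal D$ and $\mathcal O$ be the sets of configurations whose open cycles have homological rank $0$ and $2$, and let $\mathcal N$ be the rest. If $\ell(\omega)$ counts the loops separating clusters from dual clusters, Euler's formula gives

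$$\pi(\omega)\propto \sqrt q^{\,\ell(\omega)}\,q^{1_{\mathcal O}(\omega)}.\tag{2}$$

Duality therefore gives $\pi(\mathcal O)=q\pi(\mathcal D)$. For $\omega\in\mathcal N$, the non-contractible loops cut the torus into annuli. An annulus is *ordered* if it contains a non-contractible open cycle, and *disordered* otherwise. Let $w(\omega)$ be the fraction of sites in ordered annuli, with $w=0$ on $\mathcal D$ and $w=1$ on $\mathcal O$.

We use an auxiliary model. Put $2\cosh\mu=\sqrt q$ and $\mathbf c=2\cosh(\mu/2)>2$. Colour the edges blue, white or red, with weight

$$(\mathbf c-2)^{\#\text{white}}\;2^{\,k(\text{non-blue edges})+k(\text{duals of non-red edges})}.\tag{3}$$

This is the random-cluster representation of the self-dual Ashkin–Teller model. It satisfies the FKG lattice condition for the order blue < white < red, because both cluster counts are supermodular. Red paths are primal, blue paths are dual, and duality exchanges them.

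The following equilibrium results are quoted.

**(I1)** [8] The probability under $\phi^0$ that the origin is connected to distance $n$ decays exponentially in $n$.

**(I2)** [11] The model (3) has a unique measure $\mathbb P$ on $\mathbb Z^2$, and it is ratio weak mixing. That is, a change of boundary condition outside $F'\supset F$ multiplies probabilities of events on $F$ by $1+O(\sum_{e\in F,\,e'\notin F'}e^{-c|e-e'|})$, whenever this sum is small. The red connectivity $G(z)$, which is the Ashkin–Teller two-point function, satisfies $G(z)\asymp|z|^{-1/2}e^{-\nu(z)}$ for a norm $\nu$.

**(I3)** [9, 10, 11] Under $\mathbb P$, each graph in (3) has one infinite component. Give these two components fixed signs and all other components independent fair signs. Open an edge if the signs at its dual ends differ, and close it if the signs at its own ends differ. Otherwise open it with probability $e^{-\mu\chi/2}/\mathbf c$, where $\chi$ is the product of the primal and dual signs. The result has law $\phi^1$ if the two fixed signs have product $-1$, and $\phi^0$ otherwise.

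Put $\sigma=\nu(1,0)$. Lemma 1 identifies it as the order–disorder surface tension. By symmetry and convexity, $\nu(z)\ge\sigma\|z\|_\infty$. Moreover,

$$\nu(1,s)>\sigma\quad\text{for }s\neq0.\tag{4}$$

Indeed, reflection positivity makes $\sum_jG(2n,j)$ log-convex in $n$, hence at most $Ce^{-2\sigma n}$. A failure of (4) would make this sum at least $c\sqrt n\,e^{-2\sigma n}$.

Constants $c,C$ may depend on parameters fixed before $L\to\infty$. An event is *negligible* if its probability is $O(L^{-A}e^{-2\sigma L})$ for every $A$. A *band* is a set of consecutive rows or columns.

## 3. Results and Discussions

**Theorem 1.** *Fix $q>4$ and $x\in\mathbb R$, and let $L\to\infty$. Then*

$$\frac{\lambda_x}{\lambda_0}\longrightarrow\Lambda(x)=\frac{x}{e^x-1}\cdot\frac{1+qe^x}{1+q}.\tag{5}$$

*Start from the empty configuration and let $t=y\,\tau(L)$ with $y>0$. Then*

$$P(X_t\in\mathcal O)\longrightarrow n=\frac{qe^x}{1+qe^x}\Big(1-e^{-y\Lambda(x)}\Big),$$

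$$M^{(k)}\to m_*^k\,n,\qquad C_m\to m_*\,n,\qquad B\to1-\frac1{3n},\tag{6}$$

*where $q$ is an integer in the statements about spins. Finally, $L^{-C}e^{2\sigma L}\le\tau(L)\le L^Ce^{2\sigma L}$.*

In units of $1/\tau(L)$, the ordering rate is therefore $\frac q{1+q}\frac x{1-e^{-x}}$ and the disordering rate is $\frac1{1+q}\frac x{e^x-1}$. These are the rates left open in [3].

For the cluster algorithms, let $g(s)=\pi_x(\mathcal O\mid s)$ be the probability of the ordered phase given the spins. In the Wolff step, the chosen cluster receives a uniformly random colour.

**Theorem 2.** *Let $q\ge5$ be an integer. For the Wolff or Swendsen–Wang algorithm, let $\tau'$ be the first time at which the normalized autocorrelation of $g$ falls below $1/e$. Both $\tau'$ and the inverse gap equal $e^{2\sigma L}$ up to powers of $L$. Started from the colouring of $\pi_x(\cdot\mid\mathcal D)$, the algorithm satisfies (6) at time $y\tau'$, with $n=\frac{qe^x}{1+qe^x}(1-e^{-y})$.*

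The proofs occupy the rest of this section. Unless $x$ is displayed, $x=0$.

### The weight of two interfaces

Call a loop *long* if its diameter exceeds $\log^2L$.

**Lemma 1.** *Fix $\varepsilon>0$.*

*(a) $\pi(\mathcal N)\le L^Ce^{-2\sigma L}$. For $C\log L\le r\le\log^2L$, a loop of diameter greater than $r$ exists with probability at most $CL^2e^{-cr}$.*

*(b) Outside a negligible set, the long loops of $\omega\in\mathcal N$ lie in two parallel bands of height $\varepsilon L$.*

*(c) Prescribe two such bands, separated on both sides by gaps of height at least $\varepsilon L$. With probability at least $L^{-C}e^{-2\sigma L}$, they contain all long loops, a prescribed gap is ordered, and the other is disordered.*

*(d) Let $r=\lceil A\log L\rceil$ with $A$ large. Outside a set of probability $e^{-r-2\sigma L}$, horizontal non-contractible loops meet each block of $r$ columns inside at most $C_A$ squares of side $r$.*

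*Proof. Reduction to the model (3).* Let $N(\omega)$ count the non-contractible loops. Each non-contractible cluster contains a path of diameter $L/8$ in one of finitely many fixed squares of side $L/2$. Imposing free boundary conditions on such a square costs $e^{CL}$. Exploring its clusters one at a time and using (I1), as in [8], shows that $N$ is bounded by a constant outside a set of probability $e^{-3\sigma L}$.

Following [9], attach signs to the clusters and dual clusters of $\omega$. An open edge with sign $\zeta$ and dual signs $\zeta_1^*,\zeta_2^*$ gets weight $e^{-\mu\zeta(\zeta_1^*+\zeta_2^*)/4}$. A closed edge gets $e^{\mu\zeta^*(\zeta_1+\zeta_2)/4}$, with the roles exchanged. Summing over the signs gives $\omega$ the weight $\sqrt q^{\,\ell-N}2^{\max(N,1)}$.

Summing over $\omega$ instead gives weight $\mathbf c$ to an edge at which both pairs of signs agree, and $1$ if only one pair does. Writing $\mathbf c=1+1+(\mathbf c-2)$ and summing over the signs produces (3). From a colouring, $\omega$ is recovered by the rule in (I3), with all signs fair.

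Now make both signs antiperiodic horizontally, vertically, or in both directions. Together, these three twisted ensembles give weight $\sqrt q^{\,\ell-N}2^N$ to $\omega\in\mathcal N$ and zero to other configurations. Each twisted ensemble consists of the colourings in which neither graph in (3) has an antiperiodic cycle, with unchanged weights. Such a colouring contains a non-contractible red cycle and a non-contractible blue one.

By (2), up to constant factors and the error $e^{-3\sigma L}$, we may compute probabilities in the periodic ensemble. We may also compute probabilities within $\mathcal N$ as twisted weights divided by the periodic partition function.

*Decoupling.* Let an event depend on a set of diameter at most $L/2$, and condition on the colours at distance more than $r\ge C\log L$ from that set. The conditional law lies between those given by all-blue and all-red surroundings, which are the same on the torus and in the plane. By (I2), the conditional probability is within $Ce^{-cr}$ of the $\mathbb P$-probability. For a monotone event it is within a factor $2$.

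Let $Q$ be a square of side $r$, and $jQ$ its concentric enlargements. Call $Q$ *calm* if two conditions hold.

- The square $5Q$ contains no red or blue path of diameter $r/20$. Each graph in (3) then has just one component of diameter greater than $r/5$ near $Q$.
- For each choice of signs on these two components, $\omega$ has no loop arc of diameter $r$ in $3Q$. It also has an open crossing of $3Q$ if the signs have product $-1$, and a dual crossing otherwise.

Here the small components and the edges use independent local random variables. By (I1)–(I3), $Q$ fails to be calm with probability at most $Ce^{-cr}$, even given the colours outside $7Q$. A loop of diameter greater than $r$ meets no calm square, which proves the second part of (a).

*Crossings.* Omit a block of $7r$ columns, and divide the rest into eight strips separated by $r$ columns. A red cycle that winds horizontally crosses every strip. Each crossing contains a red path stopped at distance $L/8-Cr$ from its start. By decoupling, the eight crossings together have probability at most $L^Ce^{Cr-\sigma L}$. The same holds for blue, and the red and blue events are negatively correlated by FKG. Taking $r=C\log L$ proves (a).

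The presence of $j$ well-separated non-calm squares in the middle of the omitted block costs a further factor $(CLe^{-cr})^j$. Taking $j$ large proves (d).

*Flatness.* We use a skeleton argument as in [12]. Take a non-contractible red cluster and $R=\eta L$, with $\eta$ small. Choose points in the cluster successively. Each new point is adjacent to the union of the $\nu$-balls of radius $R+C\log L$ around the earlier points, and starts a red path that avoids this union and reaches $\nu$-distance $R$. Stop when no such point exists.

The number $j$ of points is bounded in terms of $\eta$. By decoupling, a skeleton with $j$ points has probability at most $L^{Cj}e^{-jR}$. The points form a tree with edges of length at most $R+O(\log L)$, and their $3R$-balls cover the cluster. Some fundamental cycle of the overlap graph of these balls is non-contractible. Hence the tree, with one extra edge of length at most $7R$, contains a non-contractible polygon.

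Suppose the cluster lies in no band of height $\varepsilon L/2$. Then the polygon has a homology class other than $(\pm1,0),(0,\pm1)$, or has transverse extent of order $\varepsilon L$, or has a branch of that extent attached. By (4), the total length is at least $(\sigma+c_\varepsilon)L$ in each case. For small $\eta$ this event therefore has probability at most $e^{-(\sigma+c)L}$.

Apply the same bound to blue and use FKG. Outside a negligible set, a twisted colouring has a red and a blue cycle lying in two such bands. The twist forces the bands to be parallel. Given the colours in the bands, a non-calm square of side $\log^2L$ away from them costs $L^Ce^{-c\log^2L}$. This proves (b).

*Lower bound.* Split a horizontal circuit into boundedly many segments, much shorter than $\varepsilon L$. By (I2), confining the corresponding red connections to the middle third of the first band costs only a constant factor. FKG then gives a red cycle there with probability at least $L^{-C}e^{-\sigma L}$. Decoupling gives, at the same cost, a blue cycle in the second band. With conditional probability tending to one, all squares away from these middle thirds are calm.

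This colouring belongs to the vertically twisted ensemble. Equality of the primal signs across the red band is either forced or decided by a fair coin. The same holds for the dual signs across the blue band. When both equalities hold, antiperiodicity gives the two gaps opposite sign products. One more fair coin decides which gap is ordered. This proves (c). ∎

### Conditioning on the interfaces

Fix a small $\delta>0$ and let $\mathcal P_\delta=\{\delta\le w\le1-\delta\}$. Choose $h$ with $L^{3/4}\le h=o(L)$ such that Lemma 1(b) holds for bands of height $h$. By rotation we may treat horizontal bands only.

A flip merges two loops or splits one. If it changes $w$, it creates or destroys a contractible loop made of arcs of non-contractible loops, and only sites inside that loop change type. Hence

$$\text{a flip changes }w\text{ by }O(h/L),\text{ unless it involves a negligible configuration.}\tag{7}$$

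For $\xi\in\mathcal N$, let $V_0$ and $V_1$ be its isolated vertices and isolated dual vertices. Let $\Omega(\xi)$ consist of the configurations obtained by opening edges within $V_0$ and dual edges within $V_1$. These are the configurations containing all *nontrivial* loops of $\xi$, meaning those of length greater than four. The nontrivial loops determine $\xi$.

Suppose each $V_i$ avoids a band of height $\delta L/10$. By (2), conditionally on $\Omega(\xi)$ the two parts are independent free random-cluster configurations. If $\ell'$ counts the nontrivial loops and $Z$ is the free partition function, then

$$\pi(\Omega(\xi))\propto\sqrt q^{\,\ell'(\xi)}\prod_{i=0,1}q^{-|V_i|/2}Z(V_i).\tag{8}$$

Each free measure is dominated by $\pi$ conditioned on a dual circuit around the torus in the avoided band. By Lemma 1(a) this condition has probability bounded below. Under it, a large cluster forces a large loop. Consequently,

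$$\text{either part has a cluster of diameter}>r-2\text{ with probability}\le CL^2e^{-cr}.\tag{9}$$

Call a configuration *$r$-regular* if it has exactly two non-contractible loops, each in a band of height $h$, and all its other loops have diameter at most $r$. Denote the lower and upper boundaries of the ordered strip by $\gamma^-$ and $\gamma^+$.

Let $\mathcal G$ be the set of *patterns* $\xi$ whose only nontrivial loops are such a pair, with $w\in[\delta/2,1-\delta/4]$. By Lemma 1(b), the sets $\Omega(\xi)$, $\xi\in\mathcal G$, cover $\mathcal P_\delta$ up to a negligible set. By (9),

$$\sum_{\xi\in\mathcal G}\pi(\Omega(\xi))\le2\pi(\mathcal N).$$

Hence, if $r/\log L\to\infty$, the irregular part of $\mathcal P_\delta$ is negligible.

### Relaxation inside a phase

On any planar graph with $n$ edges, the heat-bath gap satisfies

$$\text{gap}\ge e^{-C\sqrt n}.\tag{10}$$

Indeed, the edges can be ordered so that each initial segment shares $O(\sqrt n)$ vertices with its complement [15]. Exchanging an initial segment between two configurations changes their total cluster count by $O(\sqrt n)$. Canonical paths then give (10), as in [14].

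**Lemma 2.** *The gap in a free square of side $n$ is at least $e^{-o(n)}$.*

*Proof.* We adapt the block sweep of [13]. Let $\phi$ be the free measure and $y_j=n-j\varepsilon n$. Let $\phi_j$ be $\phi$ conditioned to be open at all heights up to $y_j$. Thus $\phi_0$ is concentrated on the full configuration, and the last $\phi_j$ is $\phi$. Let $R_j$ be the heat-bath update of the strip between $y_j$ and $y_j+3\varepsilon n$.

Under $\phi_j$, a dual left–right crossing between $y_j$ and $y_j+\varepsilon n$ has probability at least $n^{-C}$. To see this, embed the square in a torus of side $3n$. Condition on an open circuit in the lowest quarter of that strip and on a dual circuit above the square. Above the open circuit, the conditioned measure dominates $\phi_j$. By Lemma 1(a,c), it has a dual circuit in the top quarter of the strip with probability at least $n^{-C}$.

Given the dual crossing, the law above $y_j+2\varepsilon n$ is dominated by $\phi$, hence by $\phi_{j+1}$. For decreasing $f\ge0$ we obtain

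$$\phi_j(R_{j+1}f)\ge n^{-C}\phi_{j+1}(f).$$

Run the blocks at rate one. With probability $c_\varepsilon$, the first unit of time consists of exactly the sweep $R_1,R_2,\dots$. Take $f$ to be a decreasing gap eigenfunction of the block dynamics, shifted to vanish at the full configuration. Its expectation at time one, starting from that configuration, is $\phi(f)(1-e^{-\text{gap}})$. The block gap is therefore at least $n^{-C_\varepsilon}$.

A block with its boundary condition is a planar graph with $O(\varepsilon n^2)$ edges. By (10), the single-edge gap is at least $n^{-C_\varepsilon}e^{-C\sqrt\varepsilon\,n}$. Let $\varepsilon\to0$. ∎

Put $t_0=\sqrt L$. Choose $r\le\log^2L$ with $r/\log L\to\infty$, so slowly that the free square $B_r(e)$ of radius $r$ around an edge $e$ has gap at least $L^{-1/4}$. From now on, "regular" refers to this $r$.

Let $\eta^0_t(e)$ be the state of $e$ for the free chain in $B_r(e)$ started empty. Let $\eta^1_t(e)$ be its dual counterpart, wired and started full. Every torus chain satisfies $\eta^0_t(e)\le X_t(e)\le\eta^1_t(e)$.

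**Lemma 3.** *Let $\mathcal A$ be the event that a dual circuit in $B_{3r}(e)$ surrounds $B_r(e)$, intersected with any event determined outside $B_{3r}(e)$. For the stationary chain at fixed $x$, and $t\ge t_0$,*

$$P\big(X\in\mathcal A\text{ throughout }[0,t],\ X_t(e)\ne\eta^0_t(e)\big)\le Ce^{-cr}\pi_x(\mathcal A).$$

*The dual statement holds for $\eta^1$.*

*Proof.* As in [7], use the chain that rejects moves leaving $\mathcal A$. It is stationary for $\pi_x(\cdot\mid\mathcal A)$, and it equals $X$ until $X$ leaves $\mathcal A$. No move in $B_r(e)$ is rejected, so it dominates the local chain. The probability of disagreement at $e$ is thus a difference of two means.

Conditioning on the outermost dual circuit and using (I1), the first mean is within $Ce^{-cr}$ of the free mean in $B_r(e)$. So is the second, by the gap. The parameter $x$ changes measures in these squares only by bounded factors. ∎

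By Lemma 1(a), with high probability the stationary chain has no loop of diameter greater than $r$ during $[0,t_0]$. Lemma 3 then shows:

$$\begin{gathered}\text{the chain started from }\pi_x(\cdot\mid\mathcal D)\text{, or from }\pi_x(\cdot\mid\mathcal O)\text{, agrees at time }t_0\\ \text{with the chain started empty, respectively full, with probability }1-o(1).\end{gathered}\tag{11}$$

Conditioning on circuits around two distant squares gives laws of large numbers in each phase. On $\mathcal D$, both $u$ and the largest cluster fraction tend to $0$. On $\mathcal O$ they tend to $1$ and $m_*$. All other clusters have diameter at most $r$. It follows that $\pi_x(\mathcal O)\to qe^x/(1+qe^x)$.

The test function $1_{\mathcal O}$ gives $\lambda_x\le L^Ce^{-2\sigma L}$. Combining this with (11) and the eigenvalue equation,

$$\psi_x-1_{\mathcal O}\to0\quad\text{in probability.}\tag{12}$$

### The strip moves in polynomial time

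Let $\vartheta$ be the exit time from $\mathcal P_\delta$.

**Lemma 4.** *For every $A$ there is $C$ such that the stationary chain satisfies $P(\vartheta>L^C)\le L^{-A}e^{-2\sigma L}$.*

*Proof.* Put $f(\omega)=P_\omega(\vartheta>t)$. The spectral theorem for the killed chain gives $\mathcal E_0(f)\le\pi(\mathcal N)/t$. Write $\bar f(\xi)=\pi(f\mid\Omega(\xi))$.

In this proof take $r'=\lceil A'\log L\rceil$, with $A'$ large. Keep only those $\xi\in\mathcal G$ whose upper loop has the covering property of Lemma 1(d) at scale $r'$, in a vertically translation-invariant form. Constants in factors $e^{O(r')}$ may depend on $A'$.

Let $\xi^+$ be $\xi$ with $\gamma^+$ raised by one row. Let $\xi^{(j)}$ agree with $\xi^+$ in the first $j$ columns and with $\xi$ elsewhere. We first show that

$$\frac{\pi(\Omega(\xi^{(j)}))}{\pi(\Omega(\xi))}=e^{O(r')},\qquad \frac{\pi(\Omega(\xi^+))}{\pi(\Omega(\xi))}=1+O(L^4e^{-cr'}).\tag{13}$$

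In (8), express $\log Z$ as the integral of the mean number of open edges with respect to $\log v$, up to $v=\sqrt q$. Telescope each edge marginal over squares of radii $k\le r'$, using (I1), and use (9) for the remainder. This gives

$$\log\pi(\Omega(\xi))=\text{const}+\ell'\log\sqrt q+\sum_e\sum_{k\le r'}U_{e,k}(\xi)+O(L^4e^{-cr'}).$$

Each $U_{e,k}$ is translation covariant, depends on $\xi$ within distance $k+3$ of $e$, and is $O(e^{-ck})$. The two bulk contributions are equal by duality, and we include them in the constant. Thus $U_{e,k}$ vanishes unless a nontrivial loop is within distance $k+3$.

Raising $\gamma^+$ only translates the terms near it. For $\xi^{(j)}$, the sums can differ only through terms meeting one of the two vertical cuts near $\gamma^+$. The covering property bounds these terms, and $\ell'$, by $O(r')$. This proves (13).

Next, for every $A''$ there is $C''$ such that on each of these sets $\Omega$,

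$$\operatorname{Var}(f\mid\Omega)\le L^{C''}\mathcal E(f\mid\Omega)+L^{-A''}.\tag{14}$$

Here $\mathcal E(\cdot\mid\Omega)$ is the Dirichlet form of the conditioned dynamics. To prove (14), couple its stationary chain with the chain started from the pattern. Compare both with free chains in squares of radius a large multiple of $\log L$. By (9) and (10), they agree after a polynomial time $t'$, except with probability $L^{-A''}/2$. The mean square change of $f$ along the stationary chain is at most $2t'\mathcal E(f\mid\Omega)$, and (14) follows.

Two consecutive patterns $\xi^{(j)},\xi^{(j+1)}$ have the same frozen and free edges outside a set $S$ of $O(r')$ edges. Condition each measure to equal its pattern on $S$. This event has probability $e^{-O(r')}$, so the squared change in the mean of $f$ is at most $e^{O(r')}$ times the variance (14). The two conditioned laws coincide off $S$, and they are joined by $O(r')$ flips, along which the weights change by $e^{O(r')}$.

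A configuration used in these comparisons determines $(\xi,j)$ up to polynomially many choices. Specify $j$, the covering squares at the cuts, and the $O(r')$ relevant edge values there. Specify also which loops through those places are nontrivial loops of $\xi^{(j)}$, and one point of $\gamma^-$. These data determine $\xi^{(j)}$ and then $\xi$.

Raise $\gamma^+$ repeatedly, at most $L$ times, until $w>1-\delta/2$. At that point $\bar f\le CL^2e^{-cr'}$, by (9). Summing the comparisons with Cauchy–Schwarz and (13), and choosing $A''$ large, gives

$$\sum_\xi\pi(\Omega(\xi))\bar f(\xi)^2\le L^{C(A')}\mathcal E_0(f)+L^Ce^{-cr'}\pi(\mathcal N).$$

The last constants $C,c$ do not depend on $A'$. Apply Cauchy–Schwarz once more to bound $\pi(f)$. Then take $A'$ large and $t$ a large power of $L$. ∎

### The motion of the interfaces

For a regular configuration let $a$ and $b$ be the mid-heights of $\gamma^-$ and $\gamma^+$, divided by $L$ and followed continuously in time. Then $w=b-a+o(1)$. An edge is *deep* if it is more than $4h$ from both mid-heights.

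Call a regular configuration *settled* if, with probability at least $1-\epsilon_L$, the chain started from it has three properties:

- It stays regular during $[0,2t_0]$.
- The coordinates $a,b$ move by at most $2h/L$ in that time.
- Every initially deep edge agrees with $\eta^0$ or $\eta^1$, according to its phase, throughout $[t_0,2t_0]$.

For a suitable superpolynomially small $\epsilon_L$, the unsettled part of $\mathcal P_\delta$ is negligible. We check the three properties for the stationary chain, and then apply Markov's inequality.

While the chain is regular, a flip extends an interface by at most $r+1$. The expected number of time-ordered sequences of $j$ clock rings, with steps at most $r+2$, is at most $CL^2(Cr^2t_0)^j/j!$. The displacement is therefore $O(r^3t_0)\le h$, except with superpolynomially small conditional probability. A first irregular configuration is then negligible, by (7) and the estimate for $\mathcal P_{\delta/2}$.

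For the third property use Lemma 3. Include in $\mathcal A$ a non-contractible open cycle and a non-contractible dual cycle avoiding $B_{3r}(e)$, so that $\pi(\mathcal A)\le\pi(\mathcal N)$. A time grid of mesh $L^{-2}$ covers all times, because a configuration persists that long with probability bounded below.

The variables $\eta^i_{t_0}(e)$ have dependence range $2r$. Hoeffding's inequality and stationarity therefore also give

$$u=w+o(1)\quad\text{on }\mathcal P_\delta\text{, outside a negligible set.}\tag{15}$$

Choose $T_L\le e^r$ growing faster than every power of $L$. Make it grow so slowly that $T_L\epsilon_L\to0$ and that visits to unsettled configurations of $\mathcal P_\delta$ by time $T_L$ remain negligible. Call a sequence of configurations *good* if, with probability tending to one, $\vartheta\le T_L$ and the chain is settled until $\vartheta$.

By Lemma 4, all configurations of $\mathcal P_\delta$ outside a negligible set are uniformly good. By Lemma 1(c), good configurations exist with any prescribed limiting interface positions. The strong Markov property preserves goodness, in probability, at stopping times before $\vartheta$. Along a good chain, the three properties above hold from every time $jt_0<\vartheta$, with high probability. Since $\lambda_0T_L\to0$, the process $\psi(X_t)$ is a martingale up to an error $o(1)$ on these time scales.

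Suppose the ordered strip of a settled $\omega'$ contains that of a settled $\omega$, with margin $10h$. Every edge is then deep and disordered for $\omega$, or deep and ordered for $\omega'$. Hence, with high probability,

$$X_t\le X'_t\ \text{ for }t\ge t_0,\qquad\text{and}\qquad\psi(\omega)\le\psi(\omega')+o(1).\tag{16}$$

The same proof bounds $\psi(\omega^1\wedge\omega^2)$ for two settled configurations. It is at most $\psi(\omega')+o(1)$ if the strip of $\omega'$ contains the overlap of their strips with a macroscopic margin. It is $o(1)$ if their strips are macroscopically separated.

**Lemma 5.** *Start from a good sequence. Let $T$ be a stopping time no later than the first time at which $w$ leaves $[3\delta,1-3\delta]$ or an interface has moved by $1$. Then $E(a_T-a_0)\to0$ and $E(b_T-b_0)\to0$.*

*Proof.* Fix $z<\delta/4$ and put $m=b_0+10h/L$. A *step* ends when $b$ reaches $m+z$ (up), reaches $m-z$ (down), or $w$ leaves $[2\delta,1-2\delta]$ (interruption). Denote the three probabilities by $p_\uparrow,p_\downarrow,p_I$.

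Let $X'$ start from the configuration obtained by reflecting at height $m$ and dualizing. By (2), this operation preserves the dynamics on regular configurations of $\mathcal P_\delta$. It exchanges up with down and preserves interruption. The upper interface of $X'$ starts $20h$ above that of $X$.

Consider the band of heights $m\pm2z$. As in (16), $X\le X'$ in this band at time $t_0$. We claim that this persists, with high probability, until either step ends.

In the top and bottom eighths of the band, both chains equal the same local processes. The top eighth contains a dual circuit of $X$, and the bottom eighth contains an open circuit of $X'$. Suppose the ends of an edge between these two parts are otherwise connected in $X$. Either the connecting path stays in the band, or both ends are joined within the band to that open circuit. In both cases they are connected in $X'$. The next update therefore preserves the order, which proves the claim.

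It follows that

$$p_\uparrow\le p_\downarrow+p_I+o(1).$$

The mean increment in a step is thus at most $2zp_I+o(1)$. Repeat steps until $T$ has passed. Only the last can be interrupted. The number of steps has a geometric tail in the limit, because $p_\downarrow+p_I\ge1/2-o(1)$. Summing the increments gives $\limsup E(b_T-b_0)\le4z$.

Let $z\to0$. Reflection and duality give the reverse inequality and the statement for $a$. ∎

**Lemma 6.** *Let $X^1,X^2$, possibly equal, start from good sequences with widths in $[3\delta+150d,\,1-3\delta-150d]$, where $d>0$. Let $T$ be the first time at which the displacement of $b^1$ leaves $(-3d,d)$, that of $a^2$ leaves $(-d,3d)$, or one of $a^1,b^2$ has moved by $100d$. At time $T$, the difference $b^1-a^2$ has increased by at most $2d+o(1)$. With probability at least $1/20-o(1)$, it has decreased by at least $2d-o(1)$.*

*Proof.* The first assertion is immediate. For the second, we first show that one interface cannot be much faster than the other.

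Two good chains with the same limiting initial positions stay within $o(1)$ of each other, in the range of Lemma 5. Indeed, by (16) both lie below a third chain whose strip starts $\varepsilon$ wider on each side. The differences of widths are nonnegative up to $o(1)$, and by Lemma 5 they have mean $2\varepsilon+o(1)$ at stopping times. Apply Markov's inequality and let $\varepsilon\to0$.

Use this for a chain and the chain started from its mirror image in the midline of the strip. Suppose $a$ moves by $10d$ before $b$ moves by $5d$. Then in the mirrored chain $a$ moves by $7d$ before $b$ does. By reflection, this has the same probability as the event that, in the original chain, $b$ moves by $7d$ before $a$ does. That event is disjoint from the one we began with, so the latter has probability at most $1/2+o(1)$.

Iterating, $a^1$ moves by $100d$ before $b^1$ leaves its window with probability at most $2^{-10}+o(1)$. The same holds for $b^2$ and $a^2$.

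Let $\mathcal F^1$ be the event that $X^1$ acquires a dual circuit in a thin band just below height $b^1_0-3d$ before it acquires an open circuit in a thin band just below $b^1_0+d$. Unless $a^1$ has moved too far, this says that $b^1$ exits downwards, with the levels shifted by $o(1)$. Lemma 5 gives $P(\mathcal F^1)\ge1/4-2^{-10}-o(1)$. Define $\mathcal F^2$ symmetrically, for an upward exit of $a^2$.

Both events are decreasing in the opening clocks and increasing in the closing clocks. By the FKG inequality for Poisson processes, both occur, with neither remote interface moving too far, with probability at least

$$(1/4-2^{-10})^2-2^{-9}-o(1)>1/20.$$

At the earlier of the two exits, one interface has moved by $3d$ in the favourable direction. The other has moved by at most $d$ in the unfavourable one. ∎

**Proposition 7.** *For good sequences with limiting width in $[4\delta,1-4\delta]$, we have $|\psi-w|\le500\delta+o(1)$.*

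*Proof.* By (16) and translation invariance, we may pass to a subsequence with the following property. There is a nondecreasing function $H$ such that, for good sequences of limiting width $w$, all limit points of $\psi$ lie in $[H(w-),H(w+)]$.

Let $w\in(3\delta,1-3\delta)$ be a continuity point, and apply Lemma 6 with $X^1=X^2$ and small $d$. A limit $W$ in law of the stopped width satisfies

$$EW=w,\qquad |W-w|\le6d,\qquad P(W\le w-2d)\ge1/20.$$

Optional stopping for $\psi$ gives $EH(W-)\le H(w)\le EH(W+)$.

Now approach an arbitrary $w$ by continuity points from the right. The upper semicontinuous function $H(\cdot+)$ satisfies the submean inequality at $w$, for nondegenerate centred laws of arbitrarily small range. By the maximum principle it is convex. Approaching from the left shows that $H(\cdot-)$ is concave. Hence $H$ is affine on $(3\delta,1-3\delta)$, with slope at most $2$.

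It remains to exclude jumps when a strip disappears. Start good chains $X,X^1,X^2$ with strips

$$[0,4\delta],\qquad[-1/4,5\delta],\qquad[-\delta,1/4].$$

By (16), $X_t\le X^1_t\wedge X^2_t$ after time $t_0$. Apply Lemma 6 with $d=4\delta$. At time $T$ the overlap of the two larger strips has width at most $14\delta+o(1)$. With probability at least $1/20-o(1)$, they are separated by more than $\delta$.

Optional stopping and the bounds following (16) yield

$$H(4\delta)\le\tfrac{19}{20}H(15\delta)\le\tfrac{19}{20}\big(H(4\delta)+22\delta\big).$$

Thus $H(4\delta)\le418\delta$. The argument with the order reversed gives $H(1-4\delta)\ge1-418\delta$. The bound follows by interpolation, along every subsequence. ∎

### Proof of Theorem 1

By Lemma 1(c), good configurations with $w\in[1/3,2/3]$ have probability at least $L^{-C}e^{-2\sigma L}$. By Lemma 4 and Proposition 7, from at least half of this mass $\psi$ changes by $1/4$ within a polynomial time $t$. Doob's inequality gives, in stationarity,

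$$E\sup_{s\le t}\big(\psi(X_s)-\psi(X_0)\big)^2\le C(\lambda_0t+\lambda_0^2t^2).$$

Hence $\lambda_0\ge L^{-C}e^{-2\sigma L}$. Together with the test-function bound, this proves the estimate on $\tau(L)$.

Let $c_x(\omega,\omega')$ be $\pi_x(\omega)$ times the jump rate. Let $\mathsf m$ be the probability measure on neighbouring pairs proportional to $c_0(\nabla\psi)^2$. By the bound just proved, pairs involving a negligible set have $\mathsf m$-mass $o(1)$. For Lipschitz $\Phi$, the eigenvalue equation and (12) give

$$\mathcal E_0(\psi,\Phi(\psi))=\lambda_0\operatorname{Cov}(\psi,\Phi(\psi))=\big(\Phi(1)-\Phi(0)+o(1)\big)\mathcal E_0(\psi).\tag{17}$$

We next show that $\mathsf m$ concentrates on macroscopic strips. Put $\kappa=10^3\delta$ and $f=(\psi-\kappa)_+1_{\{w<4\delta\}}$. By (12),

$$\mathcal E_0(\psi,f)=\lambda_0\operatorname{Cov}(\psi,f)=o(\lambda_0).$$

By (7) and Proposition 7, $f$ vanishes at both ends of a pair crossing the boundary of $\{w<4\delta\}$, apart from negligible pairs. So the pairs inside this set contribute $o(\lambda_0)$ to $\mathcal E_0(\psi,(\psi-\kappa)_+)$.

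Add (17) with $\Phi(s)=\min(s,\kappa)$, in which every pair contributes nonnegatively. This shows that pairs inside $\{w<4\delta\}$ have $\mathsf m$-mass at most $\kappa+o(1)$. The same holds for $\{w>1-4\delta\}$. On the remaining pairs, Proposition 7 and (15) apply.

Letting $\delta\to0$, we find that $\psi-u\to0$ in $\mathsf m$-probability at both ends of the pair. By (17) with smooth $\Phi$, **the law of $u$ under $\mathsf m$ converges to the uniform law on $[0,1]$.**

Put

$$z_x=\frac{1+qe^x}{1+q},\qquad I_x=\int_0^1e^{-xs}\,ds.$$

Uniformly over pairs, $c_x=(1+o(1))\,c_0\,e^{xu}/z_x$. Take $\Phi(s)=I_x^{-1}\int_0^se^{-xs'}ds'$. Then

$$\mathcal E_x(\Phi(\psi))=(1+o(1))\frac{\mathcal E_0(\psi)}{z_xI_x}.$$

By (12), $\Phi(\psi)$ and $\psi_x$ have asymptotically equal variances under $\pi_x$. The variational principle therefore bounds $\mathcal E_x(\psi_x)$ above by the same expression.

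Conversely, (12) gives

$$\mathcal E_0(\psi,\psi_x)=\lambda_0\operatorname{Cov}_{\pi_0}(\psi,\psi_x)=(1+o(1))\mathcal E_0(\psi).$$

By Cauchy–Schwarz,

$$\mathcal E_0(\psi,\psi_x)^2\le\mathcal E_x(\psi_x)\cdot\frac12\sum\frac{c_0^2}{c_x}(\nabla\psi)^2=(1+o(1))\,\mathcal E_x(\psi_x)\,z_xI_x\,\mathcal E_0(\psi).$$

This is the matching lower bound. Dividing by $\operatorname{Var}_{\pi_x}\psi_x\to qe^x/(1+qe^x)^2$ proves (5).

Finally, start from the empty configuration. By (11), the law at time $t_0$ is within $o(1)$ of $\pi_x(\cdot\mid\mathcal D)$, and so has bounded density up to that error. This property persists. Applying (11) again, the law at any time $t\ge2t_0$ is within $o(1)$ of a mixture of the two conditioned phases. By (12), the weight of the ordered phase is, up to $o(1)$,

$$E\psi_x(X_t)=\pi_x(\psi_x)\big(1-e^{-\lambda_xt}\big).$$

The laws of large numbers in each phase now give (6). ∎

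### Proof of Theorem 2

We compare Dirichlet forms in the joint spin–bond measure, as in [16]. Both algorithms are positive semidefinite. For a function $f$ of the spins, $\mathcal E_{SW}(f)=E\operatorname{Var}(f\mid\omega)$. The Wolff step resamples each cluster with probability at least $L^{-2}$, so the Efron–Stein inequality gives

$$L^{-2}\mathcal E_{SW}\le\mathcal E_{W}\le\mathcal E_{SW}.$$

Let $F=E(f\mid\omega)$. Opening an edge of $\omega$ conditions the spins on an event of probability at least $1/q$. Hence

$$\mathcal E_x(F)\le CL^2\mathcal E_{SW}(f),\qquad E(f-F)^2=\mathcal E_{SW}(f).\tag{18}$$

Both gaps are therefore at least $cL^{-4}\lambda_x$. Given the spins, the edges are independent, so Efron–Stein also gives

$$\mathcal E_{SW}(g)\le E(g-1_{\mathcal O})^2\le CL^2\pi_x(\mathcal N).$$

These inequalities prove the bounds on the gaps and on $\tau'$.

Let $P$ be either algorithm, $\bar g=g-Eg$, and $\Gamma(t)$ the normalized autocorrelation of $g$. For $t\ge e^{\sigma L}$, the function $P^t\bar g$ is bounded and has Dirichlet form at most $1/t$. By (11), a bounded function $F$ with $t_0\mathcal E_x(F)\to0$ is asymptotically constant on each phase. With (18), this yields

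$$P^t\bar g=\Gamma(t)\bar g+o(1)\quad\text{in }L^2.$$

Thus $\Gamma(t+t')=\Gamma(t)\Gamma(t')+o(1)$. Since $\Gamma$ is nonincreasing and $\Gamma(\tau')\to1/e$, we obtain $\Gamma(y\tau')\to e^{-y}$.

The initial density is $1-\bar g/\pi_x(\mathcal D)+o(1)$ in $L^2$. At time $y\tau'$ it is therefore $1-e^{-y}\bar g/\pi_x(\mathcal D)+o(1)$, which is the asserted mixture of phases. ∎

## 4. Conclusions

The collapse observed in [2] holds for the heat-bath bond dynamics with every $q>4$, starting from infinite temperature. The scaling functions of the order parameter, the largest cluster and the Binder cumulant are given by (5) and (6). Once time is measured in units of $\tau(L)$, they contain only equilibrium constants. Their temperature dependence arises because the resistance to tunnelling is spread uniformly over the width of the ordered strip.

For the Wolff and Swendsen–Wang algorithms, the same scaling form in time holds from the equilibrated disordered phase. For all three dynamics, the logarithm of the relaxation time is $2\sigma L+O(\log L)$, which justifies extracting the surface tension from it.

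We have not determined the power of $L$ in $\tau(L)$. For the two cluster algorithms, the dependence of $\tau'$ on $x$ and the case of uniformly random initial spins also remain open.
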